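\documentclass{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\allowdisplaybreaks

\begin{document}
\title{Cubic mock theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2002, Zwegers explained Ramanujan's mock theta functions by means of indefinite quadratic forms. In this paper, we show that the cubic form $x^3$ gives rise to a second family. Its members are $q$-expansions of real-analytic modular forms of weight $2$ whose shadows are theta series with a cubic phase. These expansions can diverge for every $q\neq0$. Nevertheless, we prove that their coefficients are algebraic with bounded denominators. In level one we obtain a Rademacher-type exact formula in which cubic Weyl sums replace Kloosterman sums. We also construct an analogue, for totally real cubic fields, of the singular Doi--Naganuma lift of Borcherds.
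\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $\tau=u+iy$ lie in the upper half-plane $\H$, and put $e(x):=e^{2\pi ix}$ and $q:=e(\tau)$. The functions
\[
\eta(\tau)=\sum_{n\ge1}\leg{12}{n}q^{\frac{n^2}{24}},\qquad
E_3(\tau):=\frac{\eta(3\tau)^2\eta(12\tau)^2}{\eta(6\tau)}=\sum_{n\ge1}\leg n3 nq^{n^2}
\]
belong to Lemke Oliver's list \cite{LO} of eta-quotients which are also theta functions. Folsom, Garthwaite, Kang, Swisher and Treneer \cite{FGKST} built mock modular forms with integer coefficients whose shadows are the weight $3/2$ members of this list.

Behind their construction, and behind Ramanujan's examples, is a mechanism found by Zwegers \cite{Zw}. The terms $q^{Q(x)}$ attached to a quadratic form with one negative direction cannot be summed. If each is multiplied by a suitable value of
\[
E(z):=2\int_0^ze^{-\pi t^2}dt
\]
and the lowering operator $L:=-2iy^2\partial/\partial\overline\tau$ is applied, they add up to a convergent modular theta series $\Theta$. One then solves $L\widehat V=\Theta$. The existence of a modular solution is a general fact. What is special is that the holomorphic part of $\widehat V$ can be taken to have integral coefficients (see also \cite{BS,LS}). This fails for typical shadows: for weight $3/2$ newforms which are not unary theta functions, Bruinier and Ono \cite{BO} tie the algebraicity of a coefficient to the vanishing of a central $L$-derivative. It is therefore natural to ask whether this integrality is confined to quadratic forms. We show that it is not.

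We replace $q^{-x^2}$ by
\[
e\Big(-\frac{(x+c\tau)^3-x^3}{c}\Big)=e\big(-3x^2\tau-3cx\tau^2-c^2\tau^3\big).
\]
The exponent is no longer linear in $\tau$. As a quadratic form in $(c,x)$, it gives a period matrix for the Griffiths intermediate Jacobian of the symmetric cube of an elliptic curve. Multiplying by $E\big(\sqrt y\,(3x+2c\tau+c\overline\tau)\big)$ and applying $L$ gives
\begin{equation}\label{def_g}
g_\tau(c,x):=3y^{\frac32}(x+c\overline\tau)\,e^{-3\pi y(x+cu)^2-\pi c^2y^3}\,e\big(-3x^2u-3cxu^2-c^2u^3\big).
\end{equation}
A function on a rational vector space is called \emph{periodic} if it is supported on a lattice and invariant under a sublattice of finite index. For periodic $\Phi:\Q^2\to\C$, we define
\[
\Theta_\Phi(\tau):=\sum_{c,x\in\Q}\Phi(c,x)\,g_\tau(c,x).
\]

We say that a smooth function $f=\sum_\nu f_\nu(y)q^\nu$ has \emph{$q$-expansion} $\sum_\nu a_\nu q^\nu$ if $f_\nu(y)\to a_\nu$ as $y\to\infty$, for every $\nu$. For a harmonic Maass form with cuspidal shadow, this is the holomorphic part. A series is \emph{of integral type} if its coefficients lie in a number field and have bounded denominators.

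\begin{theorem}\label{thm_main}
Let $\Phi$ be periodic with algebraic values. There is a real-analytic modular form $\widehat V_\Phi$ of weight $2$ on a congruence subgroup, with at most linear exponential growth at the cusps, such that
\[
L\widehat V_\Phi=\Theta_\Phi,
\]
and such that $\widehat V_\Phi$ has a $q$-expansion of integral type at every cusp.
\end{theorem}

We call the $q$-expansion $V_\Phi$ at $i\infty$ a \emph{cubic mock theta function} with shadow $\Theta_\Phi$. As in the classical case, it is determined by its shadow up to a weakly holomorphic modular form. The simplest example is built from the character of $E_3$, and has level one. To describe it, for $n\equiv2\pmod 3$ we define the cubic Weyl sum
\[
W(n;c):=\sum_{j \bmod 3c}\leg j3\sin\Big(\frac{2\pi(j^3+3nj)}{27c}\Big).
\]

\begin{theorem}\label{thm_exact}
Let $\Theta(\tau):=\sum_{c,j\in\Z}\leg j3g_\tau(c,j/3)$. There is a unique smooth function $\widehat V$, bounded as $y\to\infty$, such that
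\[
L\widehat V=\Theta,\qquad \widehat V(\tau+1)=e(-\tfrac13)\widehat V(\tau),\qquad \widehat V(-1/\tau)=\tau^2\widehat V(\tau).
\]
Its $q$-expansion $V=\sum_{0<n\equiv2\,(3)}a(n)q^{n/3}$ is of integral type. Moreover, the following are true.

\smallskip\noindent\textnormal{(i)} We have
\[
a(n)=\frac{8\pi\sqrt n}{3\sqrt3}\ \sum_{c\ge1}\frac{W(n;c)}{c^{1+s}}\,I_{\frac13}\Big(\frac{4\pi n^{3/2}}{27c}\Big)\bigg|_{s=0},
\]
where the series is continued meromorphically from large $\operatorname{Re}(s)$ and is regular at $s=0$.

\smallskip\noindent\textnormal{(ii)} As $n\to\infty$, we have
\[
a(n)\sim\frac{4\sqrt2}{n^{1/4}}\sin\Big(\frac{2\pi(3n+1)}{27}\Big)\exp\Big(\frac{4\pi n^{3/2}}{27}\Big).
\]
In particular, $V$ diverges for every $q\ne0$.
\end{theorem}

\begin{remark}
By \textnormal{(ii)}, $V$ is neither a mock theta function in Ramanujan's sense nor a mixed mock modular form. A rough numerical evaluation of the relation $\widehat V(i)=0$ gives $a(2)\approx14.0$. This suggests that the $a(n)$ are rational integers, but we prove only that $V$ is of integral type.
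\end{remark}

Growth of the form $\exp(Cn^{3/2})$ is also what prevents a direct extension of Borcherds' theory to cubic fields. Borcherds \cite{Bo} extended the Doi--Naganuma lift to weakly holomorphic forms $F=\sum c_F(n)q^n$. Here $c_F(n)$ grows like $e^{C\sqrt n}$, and the lift involves $c_F$ at norms from a real quadratic field, so it converges near the cusp. With norms from a cubic field it converges nowhere. We show that it has a modular completion all the same.

Let $K$ be a totally real cubic field, not necessarily Galois, with ring of integers $\mathcal O$, different $\mathfrak d$, discriminant $D$ and norm $N$. Let $M$ be divisible by every prime dividing $D$, and let $\chi$ be an odd character modulo $M$. Put $h_e(\alpha,\beta):=\sum_{i=0}^e\alpha^i\beta^{e-i}$. For $0\ne\nu\in\mathfrak d^{-1}$ with $\nu\mathfrak d=\prod\mathfrak p^{e_\mathfrak p}$, and $p\nmid M$, we define integers $t_\nu(p^j)$ by
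\begin{equation}\label{def_t}
\prod_{\mathfrak p\mid p}h_{e_\mathfrak p}(\alpha^{f_\mathfrak p},\beta^{f_\mathfrak p})=\sum_{0\le 2j\le e}t_\nu(p^j)(\alpha\beta)^jh_{e-2j}(\alpha,\beta),
\end{equation}
where $f_\mathfrak p$ is the residue degree and $e=\sum_{\mathfrak p\mid p}e_\mathfrak pf_\mathfrak p$. We extend $t_\nu$ multiplicatively. With $n=DN(\nu)$, we set
\[
c_F^K(\nu):=\sum_{r^2\mid n,\ (r,M)=1}t_\nu(r)\chi(r)\,c_F(n/r^2).
\]
This is the usual formula for the coefficients of a base change. It reduces to $c_F(n)$ when $n$ is squarefree. On $\H^3$, we define $q$-expansions by letting $(y_1,y_2,y_3)$ tend to infinity along any ray in $\R_{>0}^3$.

\begin{theorem}\label{thm_lift}
Let $F$ be a weakly holomorphic modular form of weight $1$ on $\Gamma_0(M)$ with character $\chi$. Suppose that its only pole is at the cusp $0$, where its polar part is $\tau^{-1}\sum_{m>0}b(m)e(m/(M\tau))$, and that every $m$ with $b(m)\ne0$ divides a power of $M$. Then, after a suitable form in $M_1(\Gamma_0(M),\chi)$ is added to $F$, the series
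\[
\sum_{0\ll\nu\in\mathfrak d^{-1}}c_F^K(\nu)\,e(\tr\nu\tau)
\]
is, up to a constant term, the $q$-expansion of a real-analytic Hilbert modular form $\widehat F_K$ of weight $(1,1,1)$ and moderate growth on a congruence subgroup of $\SL_2(\mathcal O)$. Moreover, $\db\widehat F_K$ is the explicit theta series $\Omega_F$ defined in \eqref{def_OmegaF}.
\end{theorem}

\noindent\textbf{Example.} The theorem applies to $K=\Q(\cos\frac{2\pi}7)$, $M=7$, and
\[
F(\tau)=\frac{\eta(7\tau)^4}{\eta(\tau)^4}\sum_{a,b\in\Z}q^{a^2+ab+2b^2}=q+6q^2+26q^3+84q^4+\cdots.
\]

The two constructions are related by restriction to the diagonal.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm_lift}, the series $\sum_{\nu\gg0}c_F^K(\nu)q^{\tr\nu}$ equals, up to a constant and a weakly holomorphic form of weight $3$, a finite sum $\sum_i\theta_i(\kappa_i\tau)V_i(\kappa_i\tau)$. Here $\kappa_i\in\Q_{>0}$, the $V_i$ are cubic mock theta functions, and the $\theta_i$ are binary theta series for the form $\frac12\tr(t^2)$ on the elements of $K$ of trace zero.
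\end{corollary}

The theta series used here come from known restrictions of the Weil representation. The symmetric cube restriction is used in \cite{Cub} to study moments of cubic exponential sums. The restriction to $\SL_2(K)$ is related to Kazhdan's minimal representation of $D_4$ \cite{Ka}. Mao and Rallis \cite{MR} used it to prove cubic base change for cusp forms, and Lemma \ref{lem_sums} is a classical version of their matching with Kloosterman sums. Theta functions for indefinite period matrices were studied by Zharkov \cite{Zh} and Kopp \cite{Ko}. Our proof of Theorem \ref{thm_main} passes through a two-variable completion of a generating series of singular moduli \cite{Za2}. Completions of this kind were constructed in level one by Bringmann, Ehlen and Schwagenscheidt \cite{BES}, following Ehlen and Sankaran \cite{ES}. To our knowledge, the series $V_\Phi$, their integrality and exact formula, and the lift of forms with poles are new.

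\section{Preliminaries for Theorem \ref{thm_main} and Theorem \ref{thm_lift}}

\subsection{Earlier work on integral mock theta functions}
Classical mock theta functions enter our construction through the following result. It is obtained by taking linear combinations of the components of the vector-valued forms in \cite[Theorem 1.1]{LS}.

\begin{theorem}[Li--Schwagenscheidt]\label{thm_LS}
Let $\psi$ be a periodic function on $\Q$ with algebraic values. There is a harmonic Maass form of weight $1/2$ on a congruence subgroup with non-holomorphic part
\[
\sum_{x\ne0}\psi(x)\big(E(2x\sqrt y)-\sgn x\big)q^{-x^2},
\]
whose holomorphic part at every cusp is of integral type.
\end{theorem}

\subsection{Modular forms with algebraic coefficients}\label{sec_alg}
Let $\Gamma=\Gamma(N_0)$ with $24\mid N_0$. Forms of weight $1/2$ on $\Gamma$ are taken with the multiplier of $\eta$. Division by a power of $\eta$ reduces the following standard facts to the case of modular functions \cite[Chapters 3 and 6]{Sh}. The weakly holomorphic forms of a given weight and bounded pole order have a basis whose expansions at all cusps have coefficients in $\Q(e(1/N_0))$ with bounded denominators. A meromorphic form with algebraic coefficients at one cusp has algebraic coefficients at every cusp.

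\begin{lemma}\label{lem_int}
Let $\mathcal R$ be the ring of integers of a number field containing $e(1/N_0)$, and let $f$ be weakly holomorphic of weight $1/2$ on $\Gamma$. Suppose that for every $\gamma\in\mathrm{Mp}_2(\Z)$ and $m\le1$, the coefficient of $q^m$ in $f|\gamma$ lies in $\mathcal R$. Then all coefficients of all $f|\gamma$ lie in $\mathcal R$.
\end{lemma}

\begin{proof}
By the valence formula, the given coefficients determine $f$. Hence all coefficients lie in the number field and have bounded denominators. We now argue as in Sturm's theorem. Suppose that the least valuation of a coefficient at some prime $\mathfrak p$ is negative, and rescale $f$ to make it zero. Each $(f|\gamma)^{24}$ then has order greater than $24$ modulo $\mathfrak p$. The $k$th elementary symmetric function of these forms, for $\gamma\in\Gamma\backslash\SL_2(\Z)$, is $\eta^{24k}$ times a $\mathfrak p$-integral polynomial in $j$. Its order modulo $\mathfrak p$ exceeds $k$, so it vanishes modulo $\mathfrak p$. Thus every $f|\gamma$ vanishes modulo $\mathfrak p$, a contradiction.
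\end{proof}

If $f=O(e^{2\pi Ay})$, then $f_\nu(y)=O(e^{2\pi(A+\nu)y})$ uniformly in $\nu$. By dominated convergence, taking the $q$-expansion of such a function commutes with multiplication by a weakly holomorphic form.

\subsection{An error function kernel for $x_1x_2x_3$}
For $x\in\C^3$ put $N(x):=x_1x_2x_3$. For $\tau=(u_j+iy_j)_j\in\H^3$ and $(c,x)\in\R\times\R^3$, define
\[
\varphi:=e\Big(-\frac{N(x+c\tau)-N(x)}c\Big),\qquad
\ell:=\sqrt{N(y)}\Big(\sum_{j=1}^3\frac{x_j+c\tau_j}{y_j}-2ic\Big),
\]
where the quotient is read as a polynomial in $c$. Our kernel is the closed $(0,1)$-form
\[
\vartheta_\tau(c,x)=\sum_j\vartheta_j\,d\overline\tau_j:=\db\big(E(\ell)\varphi\big).
\]
Each $\vartheta_j$ is a linear form in $(c,x)$ times $e^{-\pi\ell^2}\varphi$, and
\begin{equation}\label{eq_gauss}
\big|e^{-\pi\ell^2}\varphi\big|=\exp\Big(-\pi N(y)\Big(c^2+\sum_j\frac{(x_j+cu_j)^2}{y_j^2}\Big)\Big).
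\end{equation}
For $c\neq0$ we have
\begin{equation}\label{eq_shift}
\vartheta_\tau(c,x)=e(N(x)/c)\,\vartheta_{\tau+x/c}(c,0).
\end{equation}
If $x\in\R$, and $t\in\R^3$ has coordinate sum zero, then on the diagonal
\begin{equation}\label{eq_diag}
\vartheta_{(\tau,\tau,\tau)}\big(c,(x,x,x)+t\big)=q^{|t|^2/2}\,g_\tau(c,x)\,\frac{i\,d\overline\tau}{2y^2}.
\end{equation}

Let $L_j$ be the lowering operator in $\tau_j$, and let $R_j:=2i\partial/\partial\tau_j-1/y_j$ be the raising operator from weight $-1$. We write $f^\sharp(a):=\int_\R f(x_1)e(-ax_1)dx_1$, and put
\[
Q:=c\tau_2\tau_3+x_3\tau_2+x_2\tau_3+a,\qquad m:=ac-x_2x_3,\qquad
G:=e(m\tau_1)\exp\Big(-\frac{\pi y_1|Q|^2}{y_2y_3}\Big).
\]

\begin{lemma}\label{lem_ft}
Where $Q\ne0$, we have $\vartheta^\sharp=\db\big(G/(\pi iQ)\big)$. Moreover, $R_jL_j(E(\ell)\varphi)$ is independent of $j$.
\end{lemma}

\begin{proof}
With $X_j=x_j+c\tau_j$, we have $\varphi=e(-\tau_1X_2X_3-x_1(Q-a))$ and $X_2X_3=cQ-m$. Thus
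\[
\big(\partial_{x_1}+2\pi i(Q-a)\big)\big(E(\ell)\varphi\big)=2\sqrt{y_2y_3/y_1}\;e^{-\pi\ell^2}\varphi.
\]
Completing the square, the transform of the right side is
\[
2e(m\tau_1)\exp\Big(-\frac{\pi y_1}{y_2y_3}\big(Q^2-2iQ\operatorname{Im}Q\big)\Big)=2G.
\]
Since $Q$ is holomorphic, applying $\db$ gives $2\pi iQ\,\vartheta^\sharp=2\,\db G$. This is the first claim. Let $\widetilde Q$ be $Q$ with $\tau_3$ replaced by $\overline\tau_3$. Then
\begin{equation}\label{eq_comp}
\vartheta_1^\sharp=-\frac{\overline Q}{2y_2y_3}G,\qquad
\vartheta_2^\sharp=\frac{y_1\widetilde Q}{2y_2^2y_3}G,\qquad
\vartheta_3^\sharp=\frac{y_1\overline{\widetilde Q}}{2y_2y_3^2}G.
\end{equation}
Using $|\widetilde Q|^2-|Q|^2=4my_2y_3$, we find for each $j$ that the transform of $R_jL_j(E(\ell)\varphi)$ is
\[
\frac{iy_1\overline Q}{y_2y_3}\Big(1-\frac{\pi y_1|\widetilde Q|^2}{y_2y_3}\Big)G.\qedhere
\]
\end{proof}

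The function $G$ is Siegel's Gaussian for the quadratic form $m$, of signature $(2,2)$. The factors in \eqref{eq_comp} are linear forms on the negative and positive planes. Thus $\vartheta^\sharp$ has weight $1$ in $\tau_1$ for the Weil representation, and it visibly has weight $1$ in $\tau_2$ and $\tau_3$. If we put $\tau_3=\tau_2$ and $x_3=x_2$, the signature becomes $(1,2)$, and the weights become $1/2$ in $\tau_1$ and $2$ in $\tau_2$. See \cite[Theorem 4.1]{Bo} for the resulting transformation laws of theta series.

\section{Eta-theta functions and cubic mock theta functions}

Given $\Phi$ as in Theorem \ref{thm_main}, we define a periodic function $\Psi$ on $\Q^3$ by
\[
\Psi(c,x-2t,x+t):=\tfrac12\leg{12}{6t}\Phi(c,x)
\]
for $t\in\frac16\Z$, and by zero otherwise. On $\H^2$, consider
\[
\Omega_\Psi:=\sum_{c,x_1,x_2}\Psi(c,x_1,x_2)\,\vartheta_{(\tau_1,\tau_2,\tau_2)}\big(c,(x_1,x_2,x_2)\big).
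\]
By \eqref{eq_diag}, its restriction to the diagonal is
\begin{equation}\label{eq_restr}
\eta(2\tau)\,\Theta_\Phi(\tau)\,\frac{i\,d\overline\tau}{2y^2}.
\end{equation}
The theta function appearing here is an eta-quotient, so it has no zeros and we may divide by it. It therefore suffices to find a primitive of $\Omega_\Psi$ with arithmetic coefficients. We do this by expanding an arbitrary primitive in each variable separately.

By Poisson summation in $x_1$ and Lemma \ref{lem_ft}, we have
\begin{equation}\label{eq_poisson}
\Omega_\Psi=\sum_m\db\big(e(m\tau_1)\Xi_m\big),\qquad
\Xi_m(y_1,\tau_2):=\sum_{\substack{Q\ne0\\ ac-x_2^2=m}}\Psi^\sharp(Q)\frac{e^{-\pi y_1|Q(\tau_2)|^2/y_2^2}}{\pi i\,Q(\tau_2)}.
\end{equation}
Here $Q(z)=cz^2+2x_2z+a$, the function $\Psi^\sharp$ is periodic with algebraic values, and each derivative is extended continuously across the poles. Hence, for $g\in\mathrm{Mp}_2(\Z)\times\SL_2(\Z)$ acting in weight $(\frac12,2)$, we have $\Omega_\Psi|g=\Omega_{\Psi_g}$ with $\Psi_g$ periodic and algebraic-valued. Moreover, $\Omega_\Psi$ is invariant under $\Gamma\times\Gamma$ if $N_0$ is sufficiently divisible.

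\begin{lemma}\label{lem_H}
There is a real-analytic function $H$ of weight $(\frac12,2)$ on $\Gamma\times\Gamma$, and a constant $A>0$, such that $\db H=\Omega_\Psi$ and $H|g=O(e^{2\pi A(y_1+y_2)})$ for $y_1,y_2\ge\frac12$ and all $g$.
\end{lemma}

\begin{proof}
Let $X$ be the compact modular curve of $\Gamma$. By \eqref{eq_gauss}, each $\Omega_{\Psi_g}$ and its derivatives grow at most polynomially. Twist the line bundles of weights $\frac12$ and $2$ by a large multiple of the cuspidal divisor. Then $\Omega_\Psi$ extends to a closed $C^2$ form on $X\times X$ with values in their exterior tensor product. Both twisted bundles have vanishing $H^1$, so their product does too, by the K\"unneth formula. Thus $\Omega_\Psi=\db H$. By elliptic regularity, $H$ is a continuous section on $X\times X$, and it is real-analytic on $\H^2$.
\end{proof}

Everything we prove about the pair $(H,\Psi)$ below applies equally to $(H|g,\Psi_g)$.

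\subsection{Expansion in the first variable}
Write $H=\sum_mH_m(y_1,\tau_2)e(m\tau_1)$. Let $\Xi_m^0$ be the part of $\Xi_m$ with $c=0$. For $m\ne0$, reversing the Poisson summation gives
\begin{equation}\label{eq_Xi0}
\Xi_m^0=\sum_{\substack{x_1,x_2\\ x_2^2=-m}}\Psi(0,x_1,x_2)\Big(E\Big(\frac{x_1y_2}{\sqrt{y_1}}+2x_2\sqrt{y_1}\Big)-\sgn x_2\Big)e(-2x_1x_2\tau_2).
\end{equation}
Indeed, $(E(\ell)-\sgn x_2)\varphi$ decays exponentially in $x_1$, and the proof of Lemma \ref{lem_ft} shows that its transform is $G/(\pi iQ)$. For $m=0$, only constant polynomials $Q=a$ occur in $\Xi_0^0$. As $y_2^2/y_1\to\infty$, this sum tends to the symmetrically summed series
\[
\lambda:=\sum_{a\ne0}\frac{\Psi^\sharp(a)}{\pi ia},
\]
which is algebraic by the partial fraction expansion of the cotangent. Finally, for $c\ne0$, fixed $m$ and large $y_2$, we have $|Q(\tau_2)|\ge\frac12|c|\,|\tau_2+x_2/c|^2$. Therefore
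\begin{equation}\label{eq_Xismall}
\Xi_m-\Xi_m^0=O_m(e^{-\delta y_2^2})\qquad(y_1\ge1,\ y_2\to\infty).
\end{equation}
Here and below, $\delta$ denotes a positive constant.

\begin{lemma}\label{lem_rows}
The function $S_m:=H_m-\Xi_m$ is a meromorphic modular form of weight $2$ in $\tau_2$ alone. Its poles in $\H$ are simple and lie at CM points, where $2\pi iS_m\,d\tau_2$ has algebraic residues. Its expansions at the cusps have no exponent below $-A$, and $S_m=0$ for $m<-A$.
\end{lemma}

\begin{proof}
By \eqref{eq_poisson}, $S_m$ is independent of $y_1$ and holomorphic away from the roots of the polynomials $Q$. Roots in $\H$ occur only for $m>0$, and there $dQ/dz=\pm2i\sqrt m$. As $H_m$ is smooth, this gives the poles and residues. For fixed $y_1$, the function $\Xi_m$ grows at most polynomially as $y_2\to\infty$, so Lemma \ref{lem_H} bounds the order at each cusp. If $m<-A$, then both $H_m$ and $\Xi_m$ tend to zero as $y_1\to\infty$.
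\end{proof}

We write $S_m=\sum_ns(m,n)e(n\tau_2)$ for large $y_2$.

\subsection{Expansion in the second variable}
Put
\[
\rho(\tau):=\sum_{x\ne0}\Psi(0,0,x)\big(E(2x\sqrt y)-\sgn x\big)q^{-x^2}.
\]
Let $\widehat\mu$ be a harmonic Maass form with non-holomorphic part $\rho$, as in Theorem \ref{thm_LS}. We may assume that $N_0$ was chosen so that $\widehat\mu$ is modular on $\Gamma$.

\begin{lemma}\label{lem_cols}
As $y_2\to\infty$, the coefficient of $e(n\tau_2)$ in $H(\tau,\tau_2)$ tends to
\[
F_n(\tau)=\sum_ms(m,n)q^m+
\begin{cases}
\displaystyle\sum_{2x_1x_2=-n}\Psi(0,x_1,x_2)(\sgn x_1-\sgn x_2)\,q^{-x_2^2},&n\ne0,\\[3ex]
\lambda+\rho(\tau),&n=0.
\end{cases}
\]
The functions $F_n$ for $n\ne0$, and $F_0-\widehat\mu$, are weakly holomorphic of weight $1/2$ on $\Gamma$.
\end{lemma}

\begin{proof}
The terms of $\Omega_\Psi$ with $c=x_1=0$ sum to $\db\rho(\tau_1)$. By \eqref{eq_gauss}, the others sum to $O(e^{-\delta y_2^2})$, locally uniformly in $\tau_1$. Hence the limit $F_n$ exists locally uniformly and has weight $1/2$. It is holomorphic if $n\ne0$, and $F_0-\rho$ is holomorphic. The Fourier coefficients are found by letting $y_2\to\infty$ in $H_m=S_m+\Xi_m$, using \eqref{eq_Xi0} and \eqref{eq_Xismall}. The sum over $x_1,x_2$ is finite, so the principal part is finite. The same argument for $H|(\gamma,1)$ treats the other cusps.
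\end{proof}

\begin{proposition}\label{prop_int}
We can choose $H$ so that, for every $g$, the double series $\sum s(m,n)e(m\tau_1+n\tau_2)$ attached to $H|g$ is of integral type.
\end{proposition}

\begin{proof}
Choose a $\overline\Q$-linear projection $\Pi:\C\to\C$ with kernel $\overline\Q$, and apply it to series coefficientwise. It preserves every complex vector space spanned by series with algebraic coefficients.

The curve $X$, its cusps and its CM points are defined over $\overline\Q$. By Lemma \ref{lem_rows}, there is therefore a differential of the third kind over $\overline\Q$ having the same residues as $2\pi iS_m\,d\tau_2$ away from the cusps. It follows that $\Pi S_m$ lies in the space of weakly holomorphic forms of weight $2$ with no exponent below $-A$ at any cusp. This space is finite-dimensional and independent of $m$. Let $B_1,\dots,B_k$ be its reduced echelon basis, with leading exponents $n_1,\dots,n_k$. Then
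\[
\sum_mq^m\,\Pi S_m(\tau_2)=\sum_{i=1}^kf_i(\tau)B_i(\tau_2),\qquad f_i:=\sum_m\Pi s(m,n_i)\,q^m.
\]
By Lemma \ref{lem_cols}, $f_i$ equals $\Pi F_{n_i}$ or $\Pi(F_0-\widehat\mu)$, so it is weakly holomorphic of weight $1/2$. Subtract $\sum_if_i(\tau_1)B_i(\tau_2)$ from $H$, and enlarge $A$ if necessary. All $s(m,n)$ are now algebraic. By Section \ref{sec_alg}, this property passes to $H|(\gamma,1)$ through Lemma \ref{lem_cols}, and to $H|(1,\gamma)$ through Lemma \ref{lem_rows}. So it holds for every $H|g$.

It remains to control the field and the denominators uniformly. Each $S_m$ becomes weakly holomorphic after multiplication by a monic polynomial in $j$ with integer coefficients, because singular moduli are algebraic integers. Such a polynomial is a unit of $\Z((q))$, so each individual $S_m$ is of integral type. There are finitely many translates $H|g$, and each has finitely many nonzero $S_m$ with $m\le1$. By Lemma \ref{lem_cols}, the coefficients of $q^m$, $m\le1$, in all the forms $F_n|\gamma$ with $n\neq0$ therefore lie in $d^{-1}\mathcal R$, for a single integer $d$ and a single ring of integers $\mathcal R$. By Lemma \ref{lem_int}, so do all their coefficients. The remaining column $n=0$ is of integral type by Theorem \ref{thm_LS}.
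\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
Choose $H$ as in Proposition \ref{prop_int}, and define
\[
\widehat V_\Phi(\tau):=\frac{H(\tau,\tau)}{\eta(2\tau)}.
\]
This has weight $2$ and at most linear exponential growth, and $L\widehat V_\Phi=\Theta_\Phi$ by \eqref{eq_restr}.

The coefficient of $q^\nu$ in $H(\tau,\tau)$ is the sum, over $m+n=\nu$, of the coefficients $H_{m,n}(y,y)$ of $e(m\tau_1+n\tau_2)$ in $H$. With the same notation for $\Xi^0_m$, write
\[
H_{m,n}(y,y)=s(m,n)+\Xi^0_{m,n}(y,y)+r_{m,n}(y).
\]
By \eqref{eq_Xismall}, $r_{m,n}(y)\to0$. Its derivative is given by the $(m,n)$th Fourier coefficient of the terms of $\Omega_\Psi$ with $c\ne0$. On $y_1=y_2=y$, the sum of these terms and its derivatives in $u_1,u_2$ are $O(e^{-\delta y^3})$. Integrating by parts twice in $u_1$, we obtain $r_{m,n}(y)\ll_\nu(1+|m|)^{-2}e^{-\delta y^3/2}$ for $m+n=\nu$. Thus the sum of the $r_{m,n}$ tends to zero.

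Only finitely many $s(m,n)$ with $m+n=\nu$ are nonzero. The terms of \eqref{eq_Xi0} which contribute satisfy $-x_2(x_2+2x_1)=\nu$. They are finite in number if $\nu\ne0$. If $\nu=0$, they involve $E(\frac32x_2\sqrt y)-\sgn x_2$, and their sum tends to zero. Hence $H(\tau,\tau)$ has the $q$-expansion
\[
\eta(2\tau)V_\Phi=\lambda+\sum_{m,n}s(m,n)q^{m+n}
+\sum_{x_1}\sum_{x_2\ne0}\Psi(0,x_1,x_2)\big(\sgn(x_1+2x_2)-\sgn x_2\big)q^{-x_2^2-2x_1x_2}.
\]
This series is of integral type, and so is $V_\Phi$. The same argument applies to $H|(\gamma,\gamma)$, because the reciprocal of $\eta(2\tau)$ is of integral type at every cusp. \qed

\section{An exact formula in level one}

\subsection{Modularity and integrality}
The exponential in \eqref{def_g} is $e(\frac12(x,c)Z(x,c)^T)$, where
\[
Z=-\frac12\begin{pmatrix}3(\tau+3\overline\tau)&3\overline\tau(\tau+\overline\tau)\\ 3\overline\tau(\tau+\overline\tau)&\overline\tau^2(3\tau+\overline\tau)\end{pmatrix},\qquad\det Z=3\tau\overline\tau^3.
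\]
Inverting $Z$, we find that
\[
\iint_{\R^2} g_\tau(c,x)\,e(-cc'-3xx')\,dc\,dx=\frac{g_{-1/\tau}(c',x')}{i\sqrt3}.
\]
The Gauss sum of $\leg\cdot3$ is $i\sqrt3$, so Poisson summation gives $\Theta(-1/\tau)=\Theta(\tau)$. Also $g_{\tau+1}(c,x)=e(-3x^2-3cx-c^2)g_\tau(c,x+c)$, so $\Theta(\tau+1)=e(-\frac13)\Theta(\tau)$.

Since this character is nontrivial at the cusp, the corresponding Laplacian has discrete, strictly positive spectrum. The function $\Theta$ and its derivatives decay exponentially. Hence there is a smooth, rapidly decreasing $U$ of weight $0$, with the same character, such that
\[
y^2(U_{uu}+U_{yy})=\Theta.
\]
Then $\widehat V:=2i\,\partial U/\partial\tau$ has the required properties.

The weakly holomorphic forms of weight $2$ with this character are the products of $\eta^{-8}$, the weight $6$ Eisenstein series, and a polynomial in $j$. Such a form is determined by its principal part, which proves uniqueness. Now take the function of Theorem \ref{thm_main} and average it over $\SL_2(\Z)$ against the character. The result has a $q$-expansion of integral type. It differs from $\widehat V$ by a form as above with algebraic principal part. So $V$ is of integral type.

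\subsection{Two Airy integrals}
Let $\nu=n/3>0$, and let $\Theta^\nu(y)$ be the coefficient of $e(\nu u)$ in $\Theta$. The terms with $c=0$ do not contribute. Unfolding the others by \eqref{eq_shift}, we obtain
\begin{equation}\label{eq_unfold}
\Theta^\nu(y)=6\sum_{c\ge1}\frac{W(n;c)}{c^{4/3}}\,k\big(c^{\frac23}y,c^{-\frac23}\nu\big),\qquad
k(y,\mu):=y^{\frac32}e^{-\pi y^3}\int_\R(y+iu)e^{-3\pi yu^2}e(-u^3-\mu u)\,du.
\end{equation}
We may move the path of integration to the contour $\mathcal C$ which comes in to $0$ along $\arg u=9\pi/8$ and leaves along $\arg u=-\pi/8$. This shows, uniformly for $\mu\ge0$, that
\begin{equation}\label{eq_k}
|k(y,\mu)|+|\partial_\mu k(y,\mu)|\ll y^{\frac32}(1+y)e^{-\pi y^3}.
\end{equation}

\begin{lemma}\label{lem_airy}
With $\sigma:=2\pi(6\pi)^{-1/3}$, we have
\[
\int_0^\infty k(y,\mu)e^{2\pi\mu y}\frac{dy}{y^2}=\frac\sigma3\Bi(\sigma\mu),\qquad
\int_0^\infty k(y,\mu)e^{-2\pi\mu y}\frac{dy}{y^2}=\frac\sigma{\sqrt3}\Ai(\sigma\mu).
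\]
The difference of these integrals is $\frac{4\pi}9\sqrt\mu\,I_{1/3}\big(4\pi(\mu/3)^{3/2}\big)$.
\end{lemma}

\begin{proof}
Put $p(z):=e(-z^3-\mu z)$, and
\[
J_+(y):=\int_{\mathcal C}E\big(\sqrt y\,(3u+iy)\big)p(u+iy)\,du,\qquad
J_-(y):=\int_{\mathcal C}E\big(\sqrt{3y}\,(y+iu)\big)p(u-iy)\,du.
\]
Apply $\partial_u\pm i\partial_y$ to the integrands. The $u$-derivatives integrate to zero, and we find that the two integrands in the lemma are $\frac i3J_+'(y)$ and $\frac1{\sqrt3}J_-'(y)$. Clearly $J_\pm(0)=0$.

We have $E(z)\mp1\ll|e^{-\pi z^2}|$ when $\pm\operatorname{Re}z\ge0$. So as $y\to\infty$ we may replace $E$ by $\sgn\operatorname{Re}u$ in $J_+$, and by $1$ in $J_-$. Moving the contours gives
\begin{align*}
J_+(\infty)&=-2i\int_0^\infty\Big(e^{-2\pi t^3+2\pi\mu t}+\sin\big(2\pi(t^3+\mu t)\big)\Big)dt=-i\sigma\Bi(\sigma\mu),\\
J_-(\infty)&=\int_{\mathcal C}p(u)\,du=\sigma\Ai(\sigma\mu).
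\end{align*}
The last claim follows from $\Bi(z)-\sqrt3\Ai(z)=2\sqrt{z/3}\,I_{1/3}(\frac23z^{3/2})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_exact}}
It remains to prove (i) and (ii).

\smallskip\noindent\emph{Proof of part \textnormal{(i)}.}
By \eqref{eq_unfold}, $\Theta^\nu(y)=O(e^{-\delta y^3})$ as $y\to\infty$. Solving the differential equation for the coefficient $U^\nu$ of $e(\nu u)$ in $U$ gives
\[
U^\nu(y)=-\frac{a(n)}{4\pi\nu}e^{-2\pi\nu y}+\frac1{2\pi\nu}\int_y^\infty\Theta^\nu(t)\sinh\big(2\pi\nu(t-y)\big)\frac{dt}{t^2}.
\]
Both $U$ and $\Theta$ are rapidly convergent sums of Maass cusp forms whose eigenvalues are bounded away from zero. So $U^\nu(y)$ and $\Theta^\nu(y)$ are $O(y^\delta)$ as $y\to0$. Consequently
\[
\Lambda(s):=2\int_0^\infty\Theta^\nu(y)\sinh(2\pi\nu y)\,y^{\frac{3s}2-2}dy
\]
is holomorphic for $\operatorname{Re}(s)>-2\delta/3$, and $\Lambda(0)=a(n)$. For large $\operatorname{Re}(s)$, \eqref{eq_unfold} gives
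\[
\Lambda(s)=6\sum_{c\ge1}\frac{W(n;c)}{c^{2/3+s}}\,B\big(c^{-\frac23}\nu,s\big),\qquad
B(\mu,s):=2\int_0^\infty k(y,\mu)\sinh(2\pi\mu y)\,y^{\frac{3s}2-2}dy.
\]
By \eqref{eq_k}, $B$ is holomorphic for $\operatorname{Re}(s)>-1$, and $B(\mu,s)=\mu B_1(s)+O(\mu^2)$ as $\mu\to0$. Lemma \ref{lem_airy} evaluates $B(\mu,0)$ and shows that $B_1(0)\ne0$.

Hua's estimate \cite{Hua} gives $W(n;c)\ll c^{2/3+\epsilon}$. Hence the terms $O(\mu^2)$ contribute a series which converges absolutely for $\operatorname{Re}(s)>-\frac13$. It follows that $\sum_cW(n;c)c^{-4/3-s}$ continues meromorphically past $s=0$ and is regular there. Splitting off the leading term of $I_{1/3}$ in the same way, we see that the expression in (i) is regular at $s=0$, with value $\Lambda(0)$.

\smallskip\noindent\emph{Proof of part \textnormal{(ii)}.}
Since $y|\widehat V|$ is bounded on $\H$, the coefficient of $q^\nu$ in $\widehat V$ at $y=1/\nu$ is $O(\nu)$. Thus
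\[
a(n)=\int_{1/\nu}^\infty\Theta^\nu(y)e^{2\pi\nu y}\frac{dy}{y^2}+O(n).
\]
Insert \eqref{eq_unfold}, and put $\xi=4\pi n^{3/2}/27$. By Lemma \ref{lem_airy}, the term $c=1$ is $2\sigma W(n;1)\Bi(\sigma\nu)+O(1)$. Here $W(n;1)=2\sin(2\pi(3n+1)/27)$ is bounded away from zero, so this term has the stated asymptotic. For $\mu=c^{-2/3}\nu$, the maximum of $2\pi\mu y-\pi y^3$ is $\sqrt2\,\xi/c$. By \eqref{eq_k}, the terms $2\le c\le\nu^2$ therefore contribute at most $n^{O(1)}e^{\xi/\sqrt2}$. For large $n$, each remaining term is $O(ce^{-c^2/\nu^3})$, and their sum is bounded. \qed

\section{Lifts to totally real cubic fields}

Let $\varepsilon:=\leg D\cdot$ and $\kappa_m:=M/(mD)$. Embedding $K$ in $\R^3$, we define
\begin{equation}\label{def_OmegaF}
\Omega_F:=\frac{\sqrt D}4\sum_mb(m)\kappa_m\sum_{\substack{c\in\Z,\ x\in\mathcal O\\(c,M)=1}}\chi(c)\varepsilon(c)\,e\big(-\kappa_m\overline cN(x)\big)\,\vartheta_\tau\big(\sqrt{\kappa_m}\,c,\sqrt{\kappa_m}\,x\big),
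\end{equation}
where $c\overline c\equiv1\pmod{mD}$.

The group $\SL_2(K)$ acts on the twisted tensor cube of its standard representation, a symplectic space $\Q\oplus K\oplus K\oplus\Q$ over $\Q$. The Weil representation of $\mathrm{Sp}_8$ can be realized on functions of $(c,x)\in\Q\oplus K$, with translations acting as in \eqref{eq_shift} (cf.\ \cite{MR}). Over $\R$, the partial Fourier transform in $x_1$ identifies this model with the usual one for $\SL_2\times\mathrm O(2,2)$. So $\vartheta$ has weight $(1,1,1)$ by Lemma \ref{lem_ft}.

By the invariance of theta series under rational symplectic matrices \cite{We}, every $\SL_2(K)$-translate of $\Omega_F$ is a series of the same shape with other periodic coefficients. Also, $\Omega_F$ transforms under a congruence subgroup by a character of finite order. By \cite{Se}, this character is trivial on a smaller congruence subgroup. Since $N(x)\ne0$ for $0\ne x\in K$, \eqref{eq_gauss} shows that $\Omega_F$ and its derivatives decrease rapidly at every cusp.

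We prove Theorem \ref{thm_lift} by comparing the Fourier coefficients of $\Omega_F$ with those of a Poincar\'e series.

\subsection{Cubic exponential sums}
Let $\Kl(a,b;c)$ denote the Kloosterman sum.

\begin{lemma}\label{lem_sums}
Let $c\ge1$ be prime to $M$, let $\kappa$ be a unit modulo $c$, and let $0\ne\nu\in\mathfrak d^{-1}$ and $n=DN(\nu)$. Then
\[
\frac{\varepsilon(c)}c\sum_{x\in\mathcal O/c\mathcal O}e\Big(\frac{\kappa N(x)+\tr\nu x}c\Big)=\sum_{r\mid c,\ r^2\mid n}r\,t_\nu(r)\Kl\Big(-\overline{\kappa D},\frac n{r^2};\frac cr\Big).
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, we may assume that $c=p^k$ and $\nu\in\mathcal O\otimes\Z_p$. Call the left side $S_k(\nu)$.

Suppose first that $\mathcal O\otimes\Z_p=\Z_p\times\mathcal O'$, and write $\nu=(\nu_1,\nu')$. We argue as in \cite{Za1}. The sum over the first coordinate forces $\kappa N(x')+\nu_1\equiv0\pmod{p^k}$. Detecting this by additive characters and evaluating the Gauss sums over $\mathcal O'$, we get
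\[
S_k(\nu)=\sum_{j\le k,\ p^j\mid\nu'}\varepsilon(p)^jp^j\Kl\big(\nu_1,-\overline\kappa N(\nu')/p^{2j};p^{k-j}\big).
\]
The factor of \eqref{def_t} coming from $\mathcal O'$ is $\sum_{p^j\mid\nu'}(\varepsilon(p)\alpha\beta)^jh_{e'-2j}$, where $e'=\operatorname{ord}_pN(\nu')$. The claim now follows by comparing Selberg's identity $\Kl(a,b;c)=\sum_{d\mid(a,b,c)}d\Kl(1,ab/d^2;c/d)$ with $h_ah_b=\sum_{i\le\min(a,b)}(\alpha\beta)^ih_{a+b-2i}$.

Now let $p$ be inert, so that $\varepsilon(p)=1$. If $\nu$ is a unit, we must show that $S_k(\nu)=\Kl(1,-\overline\kappa N(\nu);p^k)$. We sum both sides against a character $\omega(\kappa)$ modulo $p^k$. If $k\ge2$, only units $x$ contribute to $S_k(\nu)$, and both sides give zero for imprimitive $\omega$. If $k=1$ and $\omega$ is trivial, both give $1$. For primitive $\omega$, writing $\mathfrak g$ for Gauss sums, they give
\[
p^{-k}\omega(N\nu)\,\mathfrak g(\omega)\,\mathfrak g(\overline\omega\circ N)\qquad\text{and}\qquad\omega(-N\nu)\,\mathfrak g(\overline\omega)^2.
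\]
These agree by the Hasse--Davenport relation $\mathfrak g(\overline\omega\circ N)=\mathfrak g(\overline\omega)^3$, which holds for every conductor by the inductivity of local constants \cite{Ta}.

Finally, let $p$ be inert and $e=\operatorname{ord}_p\nu\ge1$. For $k\ge2$, the units $x$ contribute nothing, since the phase has no critical point there. A direct count gives
\[
S_0=1,\qquad S_1=-1-p,\qquad S_2=p,\qquad S_k(\nu)=p^3S_{k-3}(\nu/p^2)\quad(k\ge3),
\]
where the last expression is zero if $e=1$. The right side of the lemma satisfies the same relations. Indeed, with $h_{-1}=0$ we have
\[
h_e(\alpha^3,\beta^3)=h_{3e}(\alpha,\beta)-\alpha\beta\,h_{3e-2}(\alpha,\beta)+(\alpha\beta)^3h_{e-2}(\alpha^3,\beta^3),
\]
and for $p\mid b$ the sum $\Kl(1,b;p^k)$ equals $1$, $-1$ or $0$ according as $k=0$, $k=1$ or $k\ge2$. Induction on $e$ finishes the proof.
\end{proof}

\subsection{Primitives in weight one}
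For a function of $y_1>0$, with any other variables held fixed, put
\[
\langle f\rangle:=\lim_{\epsilon\to0}\frac1{\log(1/\epsilon)}\int_\epsilon^1f(y_1)\frac{dy_1}{y_1}.
\]
A subscript $\nu$ denotes the coefficient of $e(\tr\nu\tau)$.

\begin{lemma}\label{lem_spec}
Let $d\in\{1,3\}$, and let $\theta_1,\dots,\theta_d$ be smooth functions on $\H^d$ which are modular for a congruence subgroup of $\SL_2(\Z)$ or $\SL_2(\mathcal O)$. Suppose that $\theta_j$ has weight $-1$ in $\tau_j$ and weight $1$ in the other variables, and decreases rapidly at the cusps together with all its derivatives. Suppose also that $L_i\theta_j=L_j\theta_i$ and $R_i\theta_i=R_j\theta_j$. Then
\[
\theta_j=L_jU+\phi_j,
\]
where $U$ has weight $(1,\dots,1)$ and moderate growth, and $\phi_j$ is a cusp form killed by $R_j$ and by $L_i$ for $i\ne j$. Moreover,
\[
\langle U_\nu\rangle=0\quad(\nu\gg0),\qquad\big\langle y_1^{-1}(\theta_1-\phi_1)_\nu\big\rangle=0\quad(\nu\ne0).
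\]
\end{lemma}

\begin{proof}
The Casimir operators act on $\theta_j$ as the non-negative operators $-L_jR_j$ and $-R_iL_i$ $(i\ne j)$. By hypothesis, they all have the same effect on $\theta_j$. Hence its spectral expansion \cite{GJ} involves only components with a common eigenvalue $t^2\ge0$:
\[
\theta_j=\phi_j+\sum_{t>0}\theta_{j,t}+\int_0^\infty\theta_{j,t}\,dt.
\]
Here $\phi_j$ is the cuspidal component with $t=0$, the discrete sum is cuspidal, and the integral is Eisenstein. There is no residual spectrum in these weights. The Eisenstein integrand extends to a smooth even function of $t\in\R$. Its value at $t=0$ is killed by $R_j$, because $R_jy_j=0$. Thus
\[
U_t:=-t^{-2}R_j\theta_{j,t}
\]
is smooth at $t=0$. It is independent of $j$, and $L_jU_t=\theta_{j,t}$. We define $U:=\sum U_t+\int U_t\,dt$. Since $\theta_j$ is smooth and rapidly decreasing, these expansions converge absolutely with all derivatives, and $U$ has moderate growth.

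For $t>0$, let $a(y_1)$ and $b(y_1)$ be the coefficients of $e(\tr\nu u)$ in $U_t$ and $\theta_{1,t}/(ty_1)$. Then
\[
y_1a'=tb-2\pi\nu_1y_1a,\qquad y_1b'=-ta+2\pi\nu_1y_1b.
\]
So on $(0,1]$, the function $|a|^2+|b|^2$ is at most $e^{4\pi|\nu_1|}$ times its value at $1$. Integrating the two equations against $dy_1/y_1$ now shows that $\langle a\rangle=\langle b\rangle=0$. Dominated convergence in $t$, applied to $(ta,tb)$, gives the second mean value. If $\nu\gg0$, then the Eisenstein component $\theta_{1,0}$ has no $\nu$th coefficient, since it is killed by $R_1$ and has moderate growth. In that case $b(1)$ stays bounded as $t\to0$, and dominated convergence applied to $(a,b)$ gives the first mean value.
\end{proof}

\subsection{Proof of Theorem \ref{thm_lift}}
For a parameter $T>0$, and $z\in\H$ with $v=\operatorname{Im}z$, put
\[
f(z):=\frac12\Big(1-E\Big(\frac T{\sqrt v}-2\sqrt v\Big)\Big)e(-z).
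\]
This is $O(e^{-\delta/v})$ as $v\to0$, and $f(z)-e(-z)$ decays exponentially as $v\to\infty$. Define
\[
P(\tau):=\sum_mb(m)\sum_{\substack{c>0,\ d\in\Z\\(c,Md)=1}}\frac{\chi(c)}{c\tau+d}\,f\Big(\frac{m\,\gamma\tau}M\Big),
\]
where $\gamma\in\SL_2(\Z)$ has bottom row $(c,d)$ and upper left entry divisible by $M$. Then $P$ has weight $1$ and character $\chi$ on $\Gamma_0(M)$. The function $P-F$ has moderate growth, and $LP$ decreases rapidly with all its derivatives. The coefficient of $q^n$ in $P$ is
\begin{equation}\label{eq_Pn}
P_n(y)=\sum_mb(m)\sum_{c>0}\chi(c)\Kl(-m\overline M,n;c)\int_\R f\Big(\frac{-m}{Mc^2\tau}\Big)\frac{e(-n\tau)}{c\tau}\,du.
\end{equation}

Take $T=1$, and write $LP=LU+\phi$ by Lemma \ref{lem_spec}. Then $\phi=L(P-U-F)$. Since $\phi$ is a cusp form killed by $R$, integration by parts shows that its Petersson norm is zero. So $P-U-F\in M_1(\Gamma_0(M),\chi)$, and we add this form to $F$. Lemma \ref{lem_spec} now gives, for $T=1$,
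\begin{equation}\label{eq_meanP}
\langle P_n\rangle=c_F(n)\quad(n>0),\qquad\langle yP_n'\rangle=0\quad(n<0).
\end{equation}

We turn to $\Omega_F$. It is closed and has no terms with $c=0$. By \eqref{eq_gauss}, its $\nu$th Fourier term is therefore $\db\big(w_\nu(y)e(\tr\nu\tau)\big)$, for a unique real-analytic function $w_\nu$ which tends to zero along every ray. Suppose that $\nu_2,\nu_3>0$ and $\nu_2y_2=\nu_3y_3=T$, and let $n=DN(\nu)$. We claim that
\begin{equation}\label{eq_match}
w_\nu(y)=-\sum_{r^2\mid n,\ (r,M)=1}t_\nu(r)\chi(r)\,P_{n/r^2}\Big(\frac{r^2\nu_1y_1}n\Big).
\end{equation}

For real $c>0$, put $\xi_0=c\sqrt{N(y)}$ and $\xi_j=\xi_0u_j/y_j$. Then
\[
\vartheta_1(c,0)=\frac i{2y_1}(\xi_2+\xi_3-\xi_1-i\xi_0)\,e^{-\pi(\xi_0^2+\xi_1^2+\xi_2^2+\xi_3^2)}\,e\Big(-\frac{u_1}{y_1}\xi_2\xi_3\Big).
\]
Let $z=-\nu_2\nu_3/(c^2\tau_1)$ and $v=\operatorname{Im}z$, so that $\partial\log v/\partial\overline\tau_1=i\tau_1/(2y_1\overline\tau_1)$. Evaluating the Gaussian integral in $\xi_2,\xi_3$ gives
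\begin{align*}
\iint_{\R^2}\vartheta_1(c,0)\,e(-\nu_2\tau_2-\nu_3\tau_3)\,du_2\,du_3
&=\frac{-i\,e(-z)}{2c^2y_1\overline\tau_1}\Big(\frac T{\sqrt v}+2\sqrt v\Big)e^{-\pi(T/\sqrt v-2\sqrt v)^2}\\
&=-2\,\frac\partial{\partial\overline\tau_1}\Big(\frac{f(z)}{c^2\tau_1}\Big).
\end{align*}
Now unfold \eqref{def_OmegaF} by \eqref{eq_shift}. The terms $\pm c$ contribute equally, and $\mathcal O$ has covolume $\sqrt D$. The exponential sum which appears is that of Lemma \ref{lem_sums}, with the integer $\kappa=\kappa_m(1-c\overline c)$, so that $\overline{\kappa D}\equiv m\overline M\pmod c$. Apply the last display with $\sqrt{\kappa_m}\,c$ in place of $c$. In the $r$th term of Lemma \ref{lem_sums}, substitute $\nu_1\tau_1=n\tau/r^2$ and $c=rc'$. Then $z=-m/(Mc'^2\tau)$, and comparison with \eqref{eq_Pn} shows that the two sides of \eqref{eq_match} have the same derivative in $y_1$.

If $T$ is large in terms of $\nu$, both sides tend to zero as $y_1\to\infty$, by \eqref{eq_gauss} and the definition of $f$. Both are real-analytic in $T$. This proves \eqref{eq_match} for every $T>0$, and we now put $T=1$.

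Write $\Omega_F=\sum_j\frac i{2y_j^2}\theta_j\,d\overline\tau_j$. By Lemma \ref{lem_ft}, the $\theta_j$ satisfy the hypotheses of Lemma \ref{lem_spec}. Let $\widehat F_K$ be the resulting function $U$. The cusp form $\phi_1$ is $y_1$ times a function antiholomorphic in $\tau_1$ and holomorphic in $\tau_2,\tau_3$. So it is supported on $\nu_1<0<\nu_2,\nu_3$. For such $\nu$, \eqref{eq_meanP} and \eqref{eq_match} give
\[
\big\langle y_1^{-1}(\phi_1)_\nu\big\rangle=\big\langle y_1\,\partial w_\nu/\partial y_1\big\rangle=0.
\]
Hence $\phi_1=0$, and by symmetry $\phi_2=\phi_3=0$. Thus $\db\widehat F_K=\Omega_F$, and $\widehat F_K$ is real-analytic by elliptic regularity.

It follows that $(\widehat F_K)_\nu=w_\nu+C(\nu)$ for constants $C(\nu)$, which are the coefficients of the $q$-expansion. If $\nu$ has a negative conjugate, then moderate growth along a ray with $\tr\nu y<0$ forces $C(\nu)=0$. If $\nu\gg0$, then Lemma \ref{lem_spec}, \eqref{eq_match} and \eqref{eq_meanP} give
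\[
C(\nu)=-\langle w_\nu\rangle=c_F^K(\nu).
\]
This completes the proof. \qed

\section{Proof of Corollary \ref{cor}}
Decompose $K=\Q\oplus K_0$, where $K_0$ is the kernel of the trace. A periodic function on $\Q\oplus K$ is a finite sum of products of an algebraic-valued periodic function on $\Q^2$ and a periodic function on $K_0$. Also, $g_\tau(\sqrt\kappa\,c,\sqrt\kappa\,x)=\kappa^{-1}g_{\kappa\tau}(c/\kappa,x)$. By \eqref{eq_diag} and Theorem \ref{thm_main}, the restriction of $\Omega_F$ to the diagonal is therefore $\db\sum_i\theta_i(\kappa_i\tau)\widehat V_i(\kappa_i\tau)$, with $\theta_i$ and $V_i$ as in the statement. Hence
\[
\widehat F_K(\tau,\tau,\tau)-\sum_i\theta_i(\kappa_i\tau)\widehat V_i(\kappa_i\tau)
\]
is weakly holomorphic of weight $3$. As in the proof of Theorem \ref{thm_main}, integration by parts shows that $\sum_{\tr\nu=n}|w_\nu(y,y,y)|\to0$ for each $n$. Taking $q$-expansions gives the corollary. \qed

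\end{document}
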